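\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cu}{c_{\mathrm{u}}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\diff}{\mathrm{d}}

\begin{document}

\title[Subcritical waists and periodic orbits]{Subcritical waists and periodic orbits of Tonelli systems in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37J46, 58E05}
\keywords{Tonelli Lagrangian, Ma\~n\'e critical values, periodic orbit, waist, Smith theory}

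\begin{abstract}
We count periodic orbits of prescribed energy for Tonelli Lagrangians on closed manifolds of any dimension $n\geq2$. After adding a $C^\infty$ generic potential, there are infinitely many contractible periodic orbits on almost every energy level between $e_0$ and the Ma\~n\'e critical value of the universal cover. If the fundamental group is finite, this holds on almost every level above $e_0$. Without any perturbation or hyperbolicity, on almost every subcritical level a single waist with negative action forces infinitely many periodic orbits. An example shows that such waists need not exist, and that subcritical levels can be of contact type.
\end{abstract}

\maketitle

\section{Introduction}

On a closed surface, a Tonelli Lagrangian has infinitely many periodic orbits on almost every energy level in its subcritical range $(e_0,\cu)$, see \cite{AMMP,AM19}. In higher dimensions, the general result for this range is Contreras' theorem \cite{Con}, which gives one orbit on almost every level. For magnetic flows, one orbit was recently found on every sufficiently low level \cite{ABM}. The purpose of this paper is to prove multiplicity results on the whole subcritical range in every dimension.

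Let $M$ be a closed connected manifold of dimension $n\geq2$, and let $L:TM\to\R$ be a Tonelli Lagrangian, that is, smooth, fiberwise superlinear and with positive definite fiberwise Hessian. Its energy is $E(q,v)=\partial_vL(q,v)v-L(q,v)$. A pair $(\Gamma,T)$ in $\MM:=W^{1,2}(\R/\Z,M)\times(0,\infty)$ represents the $T$-periodic curve $\gamma(t)=\Gamma(t/T)$. The periodic orbits with energy $e$ are the critical points of the free-period action functional
\[
\SSS_e:\MM\to\R\cup\{+\infty\},\qquad \SSS_e(\gamma)=\int_0^T \big(L(\gamma,\dot\gamma)+e\big)\,\diff t,
\]
and its local minimizers are called \textbf{waists}. When we count orbits, we identify an orbit with its iterates and time translates. The Ma\~n\'e critical value $c(L)$ is the least $e$ such that $\SSS_e\geq0$ on $\MM$, and $\cu(L)$ is the least $e$ such that $\SSS_e\geq0$ on contractible curves. With $e_0(L):=\max E(\cdot,0)$ we have $e_0(L)\leq\cu(L)\leq c(L)$, and $\cu(L)=c(L)$ when $\pi_1(M)$ is finite.

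Asselle and Mazzucchelli \cite{AM20} proved that, if $\pi_1(M)$ is finite and $e_0(L)<c(L)$, there is a contractible waist on every level just above $c(L)$. They gave two multiplicity results. For a generic potential, there are infinitely many periodic orbits on an open dense set of levels just above the critical value. For one specially chosen $C^1$-small potential, the same holds on every level just above it and on almost every level just below. They observed that Ma\~n\'e's conjecture would allow a $C^\infty$ generic potential in the second statement. Our first theorem treats generic potentials without that conjecture. It also replaces the small interval by the full range of energies, and needs no assumption on $\pi_1(M)$ below the critical value.

\begin{thm}\label{t:generic}
For every Tonelli Lagrangian $L:TM\to\R$ there is a residual subset $\UU\subset C^\infty(M)$ such that, for all $U\in\UU$, the Lagrangian $L-U$ has infinitely many contractible periodic orbits
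\begin{itemize}
\item[(a)] on almost every energy level in $(e_0(L-U),\cu(L-U))$;
\item[(b)] on almost every energy level in $(e_0(L-U),\infty)$, if $\pi_1(M)$ is finite.
\end{itemize}
In both cases, these levels also form a residual subset of the interval.
\end{thm}

As in \cite{AM20}, genericity and the Birkhoff--Lewis theorem reduce the problem to the case in which all orbits are hyperbolic. Above $c(L)$, that case is covered by the work of Hingston \cite{Hin} and Rademacher \cite{Rad} on closed geodesics. Below $\cu(L)$ we prove the following statement, which involves no perturbation.

\begin{thm}\label{t:hyperbolic}
Let $L:TM\to\R$ be a Tonelli Lagrangian. For almost every $e\in(e_0(L),\cu(L))$, if all the contractible periodic orbits with energy $e$ are hyperbolic, then there are infinitely many of them.
\end{thm}

The arguments of \cite{AMMP,AM20} start from a waist whose iterates are all waists. This is automatic on orientable surfaces and for hyperbolic waists, but not in general. For waists of negative action, we show that nothing needs to be assumed on the iterates. Let $N_e(t)\in\{0,1,\dots,\infty\}$ be the number of prime periodic orbits with energy $e$ and action in $[-t,0)$.

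\begin{thm}\label{t:waist}
Let $L:TM\to\R$ be a Tonelli Lagrangian. For almost every $e<\cu(L)$ the following holds. If $L$ has a waist, or a non-degenerate periodic orbit, with energy $e$ and negative action, then it has infinitely many periodic orbits with energy $e$. More precisely,
\[
\liminf_{t\to\infty}N_e(t)/t>0.
\]
\end{thm}

On surfaces, waists of negative action exist for all $e\in(e_0(L),\cu(L))$ by \cite{AM19}, so we recover the two-dimensional theorem together with a growth rate. In any dimension, we obtain a two-sided form of the waist theorem of \cite{AM20}, under an assumption on the Aubry set. The periodic orbits in the Aubry set are the curves $\gamma\in\MM$ with $\SSS_{c(L)}(\gamma)=0$.

\begin{cor}\label{c:aubry}
Let $\pi_1(M)$ be finite and $e_0(L)<c(L)$. Assume that the Aubry set contains a periodic orbit, and that the (not necessarily minimal) periods of its periodic orbits do not fill a half-line. Then, for some $\epsilon>0$, there is a contractible waist on every level in $(c(L)-\epsilon,c(L)+\epsilon)$, and there are infinitely many periodic orbits on almost every level in $(c(L)-\epsilon,c(L))$.
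\end{cor}

The subcritical result of \cite{AM20} was obtained by making the Aubry set a single hyperbolic orbit, by means of the closing lemma of \cite{FR}. Corollary~\ref{c:aubry} also applies, for instance, to $L=\frac12|v-X|^2$, where $X$ is a Hopf vector field on an odd-dimensional sphere with any Riemannian metric.

Orbits of negative action are not always available, even just below $\cu(L)$. We check this on a system introduced by Macarini and Paternain \cite{MP}. The same computation answers negatively the question, stated in \cite{MP} and studied in \cite{DMS}, of whether the levels in $(e_0,\cu)$ always fail to be of contact type.

\begin{prop}\label{p:sol}
There is a Tonelli Lagrangian on a closed $3$-manifold with $e_0=0$ and $\cu=1/2$ such that every energy level in $(0,1/2)$ is of contact type, and all its periodic orbits have positive action.
\end{prop}

One would like Theorem~\ref{t:generic} to hold with $U=0$. We neither prove nor disprove this. In particular, we leave open whether the supercritical waists of \cite{AM20} always force infinitely many periodic orbits.

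Our proofs use equivariant cohomology modulo a large prime, a tool which in the closed geodesics problem goes back at least to Hingston \cite{Hin}. The idea of combining Smith theory with a uniform bound on the lifetime of homology classes is due to Shelukhin \cite{She}. The closest analogue of Theorem~\ref{t:waist} is a theorem of \c{C}ineli, Ginzburg and G\"urel \cite[Theorem~B]{CGG}: a non-degenerate Reeb flow on a star-shaped hypersurface with an orbit of negative mean index has infinitely many closed orbits. In both results, action and index grow in opposite directions under iteration. Here the level need not be non-degenerate or of contact type.

\subsection*{Organization of the paper}
Section~\ref{s:morse} develops Morse theory on almost every subcritical level. Section~\ref{s:waists} contains the proofs of Theorem~\ref{t:waist}, Corollary~\ref{c:aubry} and Proposition~\ref{p:sol}. Theorem~\ref{t:hyperbolic} is proved in Section~\ref{s:hyp}, and Theorem~\ref{t:generic} in Section~\ref{s:generic}.

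\section{Morse theory on subcritical levels}\label{s:morse}

\subsection{The action functional}
As in \cite[Section~2]{AM20}, we may assume that $L$ is fiberwise quadratic outside a compact set containing $\{E\leq c(L)+1\}$. Then $\SSS_e$ is $C^{1,1}$ and satisfies the Palais--Smale condition on each set $\{T_1\leq T\leq T_2\}$, for the product metric on $\MM$, see \cite{Abb}. There are constants $k_1,k_2>0$ such that
\[
\SSS_e\geq -k_2T,\qquad T\,\partial_T\SSS_e=\int_0^T(e-E)\,\diff t\leq -k_1\SSS_e+k_2T .
\]
Hence $T$ is bounded away from zero near a negative level, while near a positive level $\partial_T\SSS_e\leq-1$ for small $T$. Therefore, at non-zero levels the Palais--Smale condition holds on each set $\{T\leq K\}$. Moreover, the vector field $-\nabla\SSS_e/(1+\|\nabla\SSS_e\|^2)^{1/2}$, cut off near a compact interval of non-zero levels, has a positively complete flow. We call it the gradient flow.

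For $e>e_0(L)$ there are $k_3,\tau_0>0$ such that
\begin{equation}\label{e:short}
\SSS_e(\gamma)\geq k_3\,\ell(\gamma)^2/T+(e-e_0(L))\,T\qquad\text{whenever }T\leq\tau_0,
\end{equation}
where $\ell$ is the Riemannian length. Indeed, $L(q,v)\geq -e_0(L)+\theta_q(v)+2k_3|v|^2$ with $\theta=\partial_vL(\cdot,0)$, and $|\int_\gamma\theta|\leq \mathrm{const}\cdot\ell(\gamma)^2$ for every loop.

We denote by $\NN$ either $\MM$ or the space $\MM_{\mathrm{tor}}$ of curves having a contractible iterate, and set
\[
X_t=X_t^e:=\{\gamma\in\NN\ |\ \SSS_e(\gamma)<t\}.
\]
The circle $S^1$ acts on $X_t$ by time translation, and $\CC_\gamma$ denotes the $S^1$-orbit of $\gamma$. The iteration map $\gamma\mapsto\gamma^p$ identifies $X_{t/p}$ with the fixed set of $\Z_p\subset S^1$ in $X_t$.

\subsection{Equivariant and local cohomology}
Let $p$ be an odd prime. All coefficients are in $\F_p$, and $H_G^*$ is Borel cohomology. We write $H^*(BS^1)=\F_p[u]$ and $H^*(B\Z_p)=\F_p[u]\otimes\Lambda[y]$, with $\deg u=2$ and $\deg y=1$. For any pair of $S^1$-spaces there is the Gysin sequence
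\[
\cdots\to H^{j-2}_{S^1}\xrightarrow{\ u\ }H^j_{S^1}\to H^j\to H^{j-1}_{S^1}\to\cdots,
\]
and the Leray--Hirsch theorem gives a natural splitting $H^*_{\Z_p}=H^*_{S^1}\oplus yH^*_{S^1}$. By passing to $\Z_p$, restricting to the fixed set and setting $y=0$, we obtain degree-preserving homomorphisms
\[
\rho:H^*_{S^1}(X_t)\to H^*(X_{t/p})[u].
\]
They are defined for pairs as well, and commute with restrictions and coboundaries.

The local cohomology of an isolated critical circle $\CC_\gamma$ with value $s\neq0$ is
\[
C^*_G(\gamma):=H^*_G(X_s\cup\CC_\gamma,X_s).
\]
We omit $G$ when it is trivial. In the next lemma, all critical circles are assumed to be isolated and to have non-zero action.

\begin{lem}\label{l:local}
\begin{itemize}
\item[(i)] For each periodic orbit $\gamma$ there is $\hat\mu(\gamma)\geq0$ such that $C^j(\gamma^m)=0$ unless $|j-m\hat\mu(\gamma)|\leq\kappa$. Here $\kappa$ depends only on $n$.
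\item[(ii)] If $\gamma$ is not a $p$-th iterate, then $u$ annihilates $C^*_{S^1}(\gamma)$, and $C^j(\gamma)\cong C^j_{S^1}(\gamma)\oplus C^{j-1}_{S^1}(\gamma)$.
\item[(iii)] If $C^*(\gamma)\neq0$, then $C^*_{S^1}(\gamma^p)$ is not $u$-torsion.
\item[(iv)] Let $e>e_0(L)$, and let $\gamma$ be hyperbolic with Morse index $\mu$. Then $\gamma^m$ has index $m\mu$, the group $C^*(\gamma)$ is concentrated in degrees $\mu$ and $\mu+1$, and $\rho$ maps $C^*_{S^1}(\gamma^p)$ isomorphically onto $u^{(p-1)\mu/2}\,C^*(\gamma)[u]$.
\end{itemize}
\end{lem}

\begin{proof}
Let $k$ be a large multiple of $p$. A neighborhood of a critical circle deforms, $\Z_k$-equivariantly and without increasing the action, into the finite dimensional manifold of broken orbits with $k$ equal time steps. There the action is smooth and has the same index and nullity, see \cite[Chapter~4]{Maz} and \cite{AM19}. Thus $C^*$ and $C^*_{\Z_p}$ are local cohomologies of a smooth function in finite dimension.

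(i) Local cohomology vanishes outside the degrees between the index and the index plus the nullity. For the fixed-period functional at $\gamma^m$, both numbers differ from $m$ times the mean index $\hat\mu(\gamma)\geq0$ by an amount bounded in terms of $n$, see \cite{Bott} and \cite[Chapter~2]{Maz}. Freeing the period changes each of them by at most one.

(ii) A neighborhood of $\CC_\gamma$ maps equivariantly onto $\CC_\gamma\cong S^1/\Z_m$, where $p\nmid m$. Since $H^2(B\Z_m)=0$, the class $u$ vanishes on this neighborhood. Now apply excision and the Gysin sequence.

(iii) By the localization theorem \cite[III.3]{tD} in the finite dimensional model, restriction to the fixed set gives $u^{-1}C^*_{\Z_p}(\gamma^p)\cong C^*(\gamma)\otimes u^{-1}H^*(B\Z_p)\neq0$. The claim follows from the Leray--Hirsch splitting.

(iv) The Hessian of $\SSS_e$ is positive definite on reparametrizations. Eliminating them, as in the Jacobi--Maupertuis principle, leaves a periodic Sturm form on the normal bundle of $\gamma$, whose monodromy is the linearized Poincar\'e map. By hyperbolicity, Bott's index function \cite{Bott} is constant on the unit circle. Hence all the iterates are non-degenerate and $\ind(\gamma^m)=m\mu$.

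The local cohomologies are therefore those of the Thom spaces of the negative bundles. The negative bundle of $\gamma^p$ is the sum of its $\Z_p$-fixed part, which is the negative bundle of $\gamma$, and of a complex bundle of complex rank $(p-1)\mu/2$ with non-zero weights. Since the base is a circle, the equivariant Euler class of the latter is a non-zero multiple of $u^{(p-1)\mu/2}$. Thus restriction maps $C^*_{\Z_p}(\gamma^p)$ isomorphically onto $u^{(p-1)\mu/2}C^*(\gamma)\otimes H^*(B\Z_p)$. Finally, reduce modulo $y$.
\end{proof}

\subsection{Crossing a critical value}
Below $\cu(L)$, the Palais--Smale condition may fail along sequences of unbounded period. Struwe's monotonicity argument \cite{Str,Con} deals with one minimax value at a time. We apply it to all homology classes at once.

Let $J$ be either $(-\infty,0)$ or $(0,\infty)$. We say that $\SSS_e|_\NN$ has \textbf{finite type} on $J$ if only finitely many critical circles have their value in any given compact subinterval of $J$.

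\begin{lem}\label{l:morse}
There is a full measure set $I\subset(-\infty,\cu(L))$ with the following property. Let $e\in I$, let $\SSS_e|_\NN$ have finite type on $J$, and let $s<t$ be points of $J$ with no critical value in $(s,t)$. Then, for every odd prime $p$ and for $G=\{1\}$ or $S^1$, restriction gives an isomorphism
\[
H^*_G(X_t,X_s)\cong\bigoplus_{\SSS_e(\gamma)=s}C^*_G(\gamma),
\]
where the sum is over the critical circles with value $s$.
\end{lem}

\begin{proof}
We prove the dual statement in homology. Fix $\NN$, $p$, $G$, rational numbers $e'$ and $s<t$, and a class $z\in H^G_*(X^{e'}_t,X^{e'}_s)$. For $e\leq e'$ we have $X_t^{e'}\subset X_t^e$, so $z$ defines a class at energy $e$. Set
\[
b_z(e):=\inf\big\{\tau\in[s,t]\ \big|\ z\in\mathrm{im}\big(H^G_*(X^e_\tau,X^e_s)\to H^G_*(X^e_t,X^e_s)\big)\big\}.
\]
This is a non-decreasing function of $e$. Open subsets of $\MM$ have the homotopy type of countable CW complexes, so their homology groups are countable. By the Gysin sequence, so are the equivariant ones. Hence there are only countably many functions $b_z$. Let $I$ be the set of those $e<\cu(L)$ at which all the $b_z$ with $e'>e$ are differentiable, and fix $e\in I$.

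For $b\in J$, let $Z_b$ be the union of the critical circles with value $b$. We use Gromoll--Meyer neighborhoods of $Z_b$, see \cite[Chapter~I]{Cha}. Such a neighborhood $W$ is the union of the flow segments in a thin slab $\{|\SSS_e-b|<\eta\}$ that meet a small metric neighborhood of $Z_b$. It is open and $S^1$-invariant. The period is bounded on $W$, and the pair $(X_b\cup W,X_b)$ has the same equivariant homology as $(X_b\cup Z_b,X_b)$. If $b$ is a regular value, $W$ is empty.

Let $s<t$ be rational points of $J$, and let $0\neq z\in H_*^G(X_t,X_s)$. As cycles are compact, $z$ comes from some rational $e'>e$, and $b:=b_z(e)<t$. There is $K>0$ such that, for all small $h>0$, the class $z$ has a representative supported in $\{\SSS_{e+h}<b+Kh\}$. Since $\SSS_{e+h}=\SSS_e+hT$, on this support
\[
\SSS_e\geq b-h\quad\Longrightarrow\quad T<K+1.
\]
Apply the gradient flow for time one. A flow segment that ends outside $X_{b-h}$ stays in $\{T\leq K+2\}$ and loses less than $(K+1)h$ of action. Thus it contains a point where $\|\nabla\SSS_e\|^2=O(h)$. For small $h$, the Palais--Smale condition on $\{T\leq K+2\}$ implies that the segment lies in $W$. Hence $z$ is represented in $X_{\max\{s,b-h\}}\cup W$. In particular $W\neq\varnothing$, that is, $b$ is a critical value.

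It follows that $H_*^G(X_t,X_s)=0$ if $s,t$ are rational and $[s,t]$ contains no critical value. By exhaustion of the open sublevel sets, the same holds for real $s<t$ if $[s,t)$ contains no critical value.

Now let $s$ be critical. By what we just proved, we may take $t=s+\eta$, and compute $H_*^G(X_t,X_s)$ using rational levels on the two sides of $s$. Every non-zero class then has $b=s$, so the map
\[
H_*^G(X_s\cup W,X_s)\to H_*^G(X_t,X_s)
\]
is surjective. To see that it is injective, take a smaller Gromoll--Meyer neighborhood $W'$ in the same slab, whose closure in the slab lies in $W$. The open sets $X_s\cup W$ and $X_t\setminus(\overline{W'}\cap\{\SSS_e\geq s\})$ cover $X_t$. Their intersection $X_s\cup(W\setminus\overline{W'})$ is positively invariant, and each of its points flows into $X_s$. By the Mayer--Vietoris sequence, $H_*^G(X_s\cup W,X_s)$ is a direct summand of $H_*^G(X_t,X_s)$.
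\end{proof}

\subsection{Throwing out cycles}
Define
\[
\HH^*(t):=\varinjlim_{r\to-\infty}H^*_{S^1}(X_t,X_r).
\]
The next lemma is a uniform version of Taimanov's principle of throwing out cycles \cite{Tai}. Its proof uses Bangert's method of moving one loop at a time \cite{Ban}.

\begin{lem}\label{l:depth}
For each $e<\cu(L)$ there is $\Delta>0$, independent of $p$, $j$ and $t$, such that the image of the restriction $\HH^j(t+\Delta)\to\HH^j(t)$ is contained in $u\,\HH^{j-2}(t)$.
\end{lem}

\begin{proof}
We use piecewise smooth curves of uniformly bounded speed, defined on intervals of variable and possibly zero length. The action is additive under concatenation, which we denote by $*$.

Since $e<\cu(L)$, there is a smooth contractible loop $\beta$, based at some point $q_0$, with $\SSS_e(\beta)<0$. Choose a based homotopy $\beta_r$, $r\in[0,1]$, from the loop of duration zero to $\beta$. Extend it to $r\geq0$ by $\beta_{k+r}:=\beta^k*\beta_r$. The function $r\mapsto\SSS_e(\beta_r)$ is bounded from above and tends to $-\infty$.

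Cover $M$ by open balls $B_1,\dots,B_l$, and choose continuous functions $\chi_i\geq0$ supported in $B_i$ with $\max_i\chi_i\equiv1$. For $q\in\overline{B_i}$, choose a path $\alpha_{i,q}:[0,1]\to M$ from $q$ to $q_0$ depending smoothly on $q$. Define a loop $g_i(q,r)$ based at $q$ as follows. For $r\leq1$, it runs along $\alpha_{i,q}|_{[0,r]}$ and back. For $r\geq1$, it runs along $\alpha_{i,q}$, around $\beta_{r-1}$, and back. Set
\[
g(q,r):=g_1(q,r\chi_1(q))*\dots*g_l(q,r\chi_l(q)),
\]
omitting the factors with $\chi_i(q)=0$. The action of $g(q,r)$ is bounded from above by some $\Delta>0$, and tends to $-\infty$ uniformly in $q$ as $r\to\infty$.

For any $s<t$, the homotopy $\gamma\mapsto\gamma*g(\gamma(0),r)$ starts at the inclusion and maps $(X_t,X_s)$ into $(X_{t+\Delta},X_{s+\Delta})$. For large $r$ it maps $X_t$ into $X_s$. Thus the inclusion of these pairs vanishes in ordinary cohomology. The lemma follows from the Gysin sequence by letting $s\to-\infty$.
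\end{proof}

\section{Subcritical waists}\label{s:waists}

\begin{proof}[Proof of Theorem~\ref{t:waist}]
Take $\NN=\MM$ and $e\in I$. We may assume that $N_e(t)$ is finite for all $t$, so that $\SSS_e$ has finite type on $(-\infty,0)$. Let $\gamma$ be the given orbit. If it is an iterate of a prime orbit $\zeta$, then $\zeta$ is again a waist or non-degenerate, with negative action. So we may assume that $\gamma$ is prime.

We have $C^*(\gamma)\neq0$ for every $p$. Indeed, for a waist this group is $H^*(S^1)$. For a non-degenerate orbit it is a shift of $H^*(S^1)$, because the free circle action trivializes the negative bundle.

Set $a:=\SSS_e(\gamma)<0$, and choose $\eta\in(0,|a|)$ such that $a$ is the only critical value in $[a-\eta,a+\eta]$. For an odd prime $p$, consider the intervals
\[
J_-:=\big(p(a-\eta),pa\big],\qquad J_+:=\big(pa,p(a+\eta)\big].
\]
If $t<t'$ lie in the same one of these intervals, no critical circle with value in $[t,t')$ is a $p$-th iterate. By Lemmas~\ref{l:morse} and~\ref{l:local}(ii), $H^*_{S^1}(X_{t'},X_t)$ is $u$-torsion. Hence
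\begin{equation}\label{e:localized}
u^{-1}\HH^*(t')\cong u^{-1}\HH^*(t).
\end{equation}
On the other hand, for $t$ slightly larger than $pa$, the module $H^*_{S^1}(X_t,X_{pa})$ contains $C^*_{S^1}(\gamma^p)$, which is not $u$-torsion by Lemma~\ref{l:local}(iii). So $\HH^*(t)$ and $\HH^*(pa)$ cannot both be $u$-torsion. By \eqref{e:localized}, for one of the two intervals, which we call $J_0$, none of the modules $\HH^*(t)$ with $t\in J_0$ is $u$-torsion.

For $t\in J_0$, let $\nu(t)$ be the least degree of a non-torsion class in $\HH^*(t)$. This is a variant of the Fadell--Rabinowitz index \cite{FaRa}. By \eqref{e:localized}, non-torsion classes restrict to non-torsion classes. Therefore $\nu$ is non-decreasing, and Lemma~\ref{l:depth} gives
\[
\nu(t+\Delta)\geq\nu(t)+2\qquad\text{whenever }t,\ t+\Delta\in J_0.
\]
By Lemma~\ref{l:morse}, $\nu$ changes only across critical values. Call $s$ a jump if $\nu(t)>\nu(s)$ for all $t>s$ in $J_0$. The interior of $J_0$ contains at least $p\eta/\Delta-2$ jumps.

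At such a jump $s$, a non-torsion class in $\HH^{\nu(s)}(s)$ does not extend beyond $s$, so its coboundary is non-zero. By Lemmas~\ref{l:morse} and~\ref{l:local}(i),(ii), there are a prime orbit $\zeta$ and an integer $m\geq1$ such that
\begin{equation}\label{e:carrier}
s=m\,\SSS_e(\zeta),\qquad |\nu(s)+1-m\hat\mu(\zeta)|\leq\kappa.
\end{equation}
Suppose that the same $\zeta$ occurs for the jumps $s_1<\dots<s_k$, with orders of iteration $m_1,\dots,m_k$. Since $\SSS_e(\zeta)<0$, we have $m_1>\dots>m_k$. Since $\nu(s_1)<\dots<\nu(s_k)$, \eqref{e:carrier} yields
\[
k-1\leq\nu(s_k)-\nu(s_1)\leq(m_k-m_1)\hat\mu(\zeta)+2\kappa\leq2\kappa.
\]
All these prime orbits have action in $[-2p|a|,0)$. We conclude that
\[
N_e(2p|a|)\geq\frac{p\eta/\Delta-2}{2\kappa+1}
\]
for every odd prime $p$, with constants independent of $p$. The theorem follows from Bertrand's postulate and the monotonicity of $N_e$.
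\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:aubry}]
We use a two-sided version of the period barrier of \cite[Lemma~2.1]{AM20}. Write $c=c(L)=\cu(L)$. Let $w$ be a contractible iterate of a periodic orbit in the Aubry set, with period $T_w$. By \eqref{e:short} and our assumption, there are $\tau_1<T_w<\tau_2$ that are not periods of orbits in the Aubry set. The minimum $\delta$ of $\SSS_c$ on $\{T=\tau_1\}\cup\{T=\tau_2\}$ is attained, and hence positive.

If $|e-c|<\delta/(2\tau_2)$, then $\SSS_e>\delta/2$ on this set, while $\SSS_e(w)=(e-c)T_w<\delta/2$. Thus the minimum of $\SSS_e$ on the contractible curves with $\tau_1\leq T\leq\tau_2$ is attained at an interior point, which is a waist. For $e<c$ its action is at most $\SSS_e(w)<0$, and Theorem~\ref{t:waist} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sol}]
Let $M$ be a compact quotient of the group $\mathrm{Sol}$, with coordinates $(x,y,z)$ and left-invariant momenta $P_x=e^zp_x$, $P_y=e^{-z}p_y$, $P_z=p_z$. The Tonelli Hamiltonian
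\[
H=\tfrac12\big((P_x+1)^2+P_y^2+P_z^2\big)
\]
has $e_0=0$ and $\cu=1/2$, see \cite[Section~3.1]{MP}. Let $\lambda$ be the Liouville form and set $g:=P_x(P_x+1)$. Hamilton's equations give
\[
\lambda(X_H)=g+P_y^2+P_z^2,\qquad \dot P_z=P_y^2-g.
\]
For $f:=P_z(1-\epsilon g)$ we obtain
\[
(\lambda+\diff f)(X_H)=2P_y^2+P_z^2+\epsilon\,(g^2-gP_y^2-P_z\dot g).
\]
On a level $H=e\in(0,1/2)$, we have $g\neq0$ wherever $P_y=P_z=0$. By compactness, the right-hand side is positive on the whole level for small $\epsilon>0$. So $\lambda+\diff f$ restricts to a contact form. The action of a periodic orbit is the integral of this form along it, and is therefore positive.
\end{proof}

\section{Hyperbolic periodic orbits}\label{s:hyp}

\begin{proof}[Proof of Theorem~\ref{t:hyperbolic}]
Passing to a double cover changes neither $e_0$, nor $\cu$, nor the statement, so we may assume that $M$ is orientable. Take $\NN=\MM_{\mathrm{tor}}$ and $e\in I$ with $e>e_0(L)$. Suppose that $\NN$ contains only finitely many prime periodic orbits $\zeta_1,\dots,\zeta_h$ with energy $e$, all hyperbolic. Then $\SSS_e|_\NN$ has finite type on $(0,\infty)$.

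Fix a prime $p$ larger than $n$ and than all the indices $\ind(\zeta_i)$. Let $d=1$ if $n$ is even, $d=2$ if $n$ is odd, and set $D:=dp$. Then
\[
D-1\equiv d-1\equiv n\pmod 2,\qquad d+1\leq n\leq D-1.
\]
For $A\in H^{D-1}_{S^1}(X_t)$, write
\[
\rho(A)=\sum_{i\equiv d-1\ (\mathrm{mod}\ 2)} a_i\,u^{(D-1-i)/2},\qquad a_i\in H^i(X_{t/p}).
\]
We call $A$ \textbf{admissible} if $a_{d-1}=0$. In that case $a_i=0$ for all $i\leq d$. We will construct an admissible class and extend it to all sublevel sets.

By \eqref{e:short}, for small $t_0>0$ the set $X_{t_0}$ is the disjoint union of the open sets $Y:=X_{t_0}\cap\{T<\tau_0\}$ and $Y':=X_{t_0}\cap\{T>\tau_0\}$. Moreover $X_0\subset Y'$, and the loops in $Y$ are very short. Taking the mean of a loop in a Euclidean embedding of $M$ and projecting back defines an $S^1$-invariant map $\pi:Y\to M$. Choose $0\neq\omega\in H^n(M)$. Let $A_0\in H^{D-1}_{S^1}(X_{t_0})$ be equal to $u^{(D-1-n)/2}\pi^*\omega$ on $Y$ and to $0$ on $Y'$. This class is non-zero, as its restriction to the constant curves of a small fixed period shows. It is admissible because $n>d-1$.

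Let $t_0\leq s<t$, with no critical value in $(s,t)$. We claim that every admissible class $A$ on $X_s$ has an admissible extension to $X_t$. The interval $(s/p,t/p)$ contains no critical value either, so Lemma~\ref{l:morse} applies to both $(X_t,X_s)$ and $(X_{t/p},X_{s/p})$. The obstruction to extending $A$ is the coboundary
\[
\delta A\in\bigoplus_{\SSS_e(\gamma)=s}C^D_{S^1}(\gamma).
\]

If $\gamma=\zeta_i^m$ with $p\nmid m$, Lemma~\ref{l:local}(ii),(iv) shows that $C^*_{S^1}(\gamma)$ is concentrated in degree $m\,\ind(\zeta_i)$. This number is either zero or prime to $p$, so it differs from $D$.

If $\gamma=\xi^p$, set $\mu:=\ind(\xi)$. By Lemma~\ref{l:local}(iv), $C^D_{S^1}(\gamma)=0$ unless $p\mu\leq D$, that is, unless $\mu\leq d$. In that case $C^*(\xi)$ vanishes in degrees larger than $d+1$. But the coefficients $\delta a_i$ of $\rho(\delta A)$ have degree at least $d+2$, since $A$ is admissible. As $\rho$ is injective on $C^*_{S^1}(\xi^p)$, the $\gamma$-component of $\delta A$ vanishes.

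Thus $A$ extends to a class $A'$ on $X_t$. Its coefficient $a'_{d-1}$ vanishes on $X_{s/p}$, so it is the image of some
\[
b\in\bigoplus_{\SSS_e(\xi)=s/p}C^{d-1}(\xi).
\]
Only orbits $\xi$ of index $\mu\leq d-1$ contribute to this sum, and for them $(D-d)/2\geq(p-1)\mu/2$. By Lemma~\ref{l:local}(iv), we have $b\,u^{(D-d)/2}=\rho(B)$ for some $B\in H^{D-1}_{S^1}(X_t,X_s)$. Subtracting the image of $B$ from $A'$ gives an admissible extension of $A$, and proves the claim.

By induction on the critical values, $A_0$ extends to $X_t$ for every $t>t_0$. The extensions vanish on $X_0$, so they lift to $\HH^{D-1}(t)$. Since $A_0\neq0$, the restriction $\HH^{D-1}(t)\to\HH^{D-1}(t_0)$ is non-zero for all $t>t_0$. However, applying Lemma~\ref{l:depth} $D$ times shows that for $t=t_0+D\Delta$ its image lies in $u^D\HH^{-D-1}(t_0)=0$. This is a contradiction.
\end{proof}

\section{Generic multiplicity}\label{s:generic}

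\subsection{Periodic orbits of twist type}
The $3$-jet of the Poincar\'e map of a prime periodic orbit, restricted to its energy level, is defined up to conjugation in the real algebraic group $\mathcal J$ of $3$-jets of symplectomorphisms of $(\R^{2n-2},0)$. The orbit is of \textbf{twist type} if two conditions hold. First, the eigenvalues on the unit circle are $\lambda_1^{\pm1},\dots,\lambda_q^{\pm1}$ with $q\geq1$, and $\prod\lambda_i^{k_i}\neq1$ whenever $1\leq\sum|k_i|\leq4$. Second, the matrix of the first non-linear terms of the Birkhoff normal form on a center manifold is invertible. By the Birkhoff--Lewis theorem \cite[Theorem~3.3.A.1]{Kli}, every neighborhood of such an orbit in its energy level contains infinitely many periodic orbits.

The jets that are hyperbolic or of twist type form a dense, conjugation invariant subset of $\mathcal J$, see \cite{KT}. This subset is semi-algebraic, since the normal form is computed from the jet by algebraic operations. The Zariski closure of its complement is therefore nowhere dense and invariant, and it is the zero set of a polynomial $\Pi_0$. For $k\geq1$, set $\Pi_k:=\det(P^k-\mathrm{id})$, where $P$ is the linear part of the jet.

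We call a prime orbit \textbf{regular} if no $\Pi_k$, $k\geq0$, vanishes on its jet. A regular orbit is non-degenerate, and is hyperbolic or of twist type. We will use the local perturbation theorem of Carballo and Miranda \cite{CM}, also stated in \cite[Section~4]{CMP}, in the following form.

\begin{thm}[Carballo--Miranda]\label{t:CM}
Let $\gamma$ be a prime periodic orbit of a Tonelli Lagrangian $L$ with energy $e>e_0(L)$, and let $Q\subset\mathcal J$ be open, dense and invariant under conjugation. There is $V\in C^\infty(M)$ such that $\gamma$ is also an orbit of $L-V$ and, as such, has its jet in $Q$.\hfill\qed
\end{thm}

Perturbations by potentials require an arc of $\gamma$ whose points are visited only once per period, compare \cite{Ber}. For $e>e_0(L)$ such an arc exists. Indeed, the velocity never vanishes and is determined by its direction, so a prime orbit passes through each oriented direction at most once. If every direction of $\gamma$ were also traversed backwards, we would get an orientation reversing involution of the circle without fixed points, which is impossible. Hence there is an open interval of times whose directions are not traversed backwards. In this interval the self-intersection times are isolated.

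\subsection{Regularity on almost every level}
The generic statement of \cite{CM} concerns one energy level at a time. We need a measure theoretic version of it.

\begin{lem}\label{l:regular}
There is a residual subset $\UU\subset C^\infty(M)$ such that, for each $U\in\UU$ and almost every $e>e_0(L-U)$, all the prime periodic orbits of $L-U$ with energy $e$ are regular.
\end{lem}

\begin{proof}
For an integer $K\geq1$, let $\mathcal B_K$ be the set of pairs $(U,e)$ with the following properties: $e_0(L-U)+1/K\leq e\leq K$, and $L-U$ has a prime orbit with energy $e$ and period $T\leq K$ on which some $\Pi_k$ with $kT\leq K$ vanishes. This set is closed. Indeed, periods are locally bounded away from zero, and if prime orbits converge to the $l$-th iterate of a prime orbit with $l\geq2$, then $\Pi_l$ vanishes on the latter. Hence the measure of the slice $\{e\ |\ (U,e)\in\mathcal B_K\}$ is an upper semicontinuous function of $U$. The set $\UU$ on which all these measures vanish is a $G_\delta$, and it remains to prove that it is dense.

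Fix $U_0$, and a sequence $V_1,V_2,\dots$ spanning a dense subspace of $C^\infty(M)$. Rescale the $V_i$ so that $U_\sigma:=U_0+\sum\sigma_iV_i$ converges uniformly for $\sigma\in[-1,1]^{\mathbb N}$ and lies in a prescribed neighborhood of $U_0$. Give this cube the product probability measure. By Fubini's theorem it suffices to prove that, for fixed $e$ and almost every $\sigma$ with $e_0(L-U_\sigma)<e$, all the prime orbits of $L-U_\sigma$ with energy $e$ are regular.

The space of pairs consisting of a parameter $\sigma$ and a prime orbit is second countable, so we may work near one such pair, with orbit $\gamma$. Choose coordinates with $\dot q_1\neq0$ at $\gamma(0)$. Use the section $\{q_1=0\}$ in the energy level of the dual Hamiltonian, with symplectic coordinates $x=(q_2,\dots,q_n,p_2,\dots,p_n)$. The nearby orbits are the fixed points of a Poincar\'e map $\Phi_U(x)$, which is smooth in $(U,x)$.

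The derivative of $\Phi_U(x)$ with respect to $U$ is surjective at $\gamma$. Otherwise, by the variation of constants formula, there would be a solution of the linearized flow, tangent to the energy level and not parallel to the flow, whose base component $\xi$ satisfies
\[
\int_0^T \diff V(\gamma)\,\xi\,\diff t=0
\]
for all $V$ that vanish on $\gamma$ and are supported near an arc visited only once. The normal part of $\xi$ would then vanish along this arc. Since it solves the reduced Jacobi equation, it would vanish identically, and the solution would be parallel to the flow, a contradiction. By density, finitely many of the directions $V_i$ already give surjectivity. Sard's theorem in these directions, and Fubini's theorem in the remaining ones, show that for almost every nearby $\sigma$ all the nearby fixed points are non-degenerate.

We may thus work near a non-degenerate orbit, which continues to a smooth family $\gamma_U$. Fix $k\geq0$, and let $F(U)$ be the value of $\Pi_k$ on the jet of $\gamma_U$. We claim that $F$ does not vanish to infinite order at any $U$. Apply Theorem~\ref{t:CM} to $L-U$ and $Q=\{\Pi_k\neq0\}$. The resulting potential $V$ has $\diff V=0$ along $\gamma_U$, and after subtracting a constant also $V=0$ there. Hence $\gamma_U$ is an orbit of $L-U-rV$ with energy $e$ for every $r\in\R$. Its jet is real analytic in $r$, since the coefficients of the variational equations along this fixed orbit are polynomial in $r$. The value of $\Pi_k$ on this jet is non-zero for $r=1$, and equals $F(U+rV)$ for small $r$. This proves the claim.

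By density of the span of the $V_i$, at each zero of $\sigma\mapsto F(U_\sigma)$ some partial derivative of finite order is non-zero. The zero set is therefore covered by the countably many Borel sets
\[
\{\partial^\beta F=0,\ \partial_i\partial^\beta F\neq0\}.
\]
Each of them meets every line parallel to the $i$-th axis in a discrete set, and so has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:generic}]
Let $\UU$ be given by Lemma~\ref{l:regular}, and set $L':=L-U$ with $U\in\UU$. For almost every $e>e_0(L')$, all the prime orbits with energy $e$ are regular.

Suppose that one of these orbits is of twist type and has a contractible iterate. The Birkhoff--Lewis theorem gives infinitely many periodic orbits in a tubular neighborhood of it. They are homotopic to its iterates, so they have contractible iterates as well.

Otherwise, all the contractible orbits with energy $e$ are hyperbolic. For almost every such $e<\cu(L')$ there are infinitely many of them by Theorem~\ref{t:hyperbolic}. This proves (a).

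For (b), it remains to consider the hyperbolic case with $e>\cu(L')=c(L')$. The lift of the flow on this level to the compact universal cover is a reparametrized Finsler geodesic flow \cite{CIPP}. A simply connected closed manifold whose closed geodesics are all hyperbolic has infinitely many of them, by the theorem of Hingston and Rademacher \cite{Hin,Rad}, whose Morse theoretic proof applies to Finsler metrics. This proves (b).

Finally, for each $N$, the levels carrying at least $N$ non-degenerate prime orbits with a contractible iterate form an open set. We have shown that it has full measure in the interval under consideration. The intersection of these sets is therefore residual.
\end{proof}

\end{document}
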